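\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pr}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\artanh}{artanh}

\title{Large deviations for hyperbolic hypersurfaces and deep nests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Kostlan random hypersurface of degree $d$ in $\pr^n$ is hyperbolic with probability $\exp(-(\gamma_n+o(1))d^{n+1})$, and we identify $\gamma_n$ as the value of a concave extremal problem for the Monge--Amp\`ere energy. More generally, we determine the large deviations of the depth of nests, for all depths proportional to $d$. Conditioned on having such a nest, the hypersurface has a deterministic limit shape, which is invariant under rotations about the centre of the nest. For plane curves we obtain $0.0799<\gamma_2<0.0995$.
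\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article determines how rare hyperbolic hypersurfaces of large degree are, and what most of them look like. We fix $n\ge2$ throughout.

\begin{definition}
Let $F$ be a real form of degree $d$ defining a non-singular hypersurface in $\pr^n$, with real part $Z(F)\subset\pr^n(\R)$. The form $F$ is \emph{hyperbolic} if there is a real point outside $Z(F)$ such that $F$ has only real roots on each real line through that point.

An \emph{oval} is a component of $Z(F)$ which is the boundary of a compact connected $n$-dimensional submanifold $D$ over which the covering $S^n\to\pr^n(\R)$ is trivial. Distinct ovals $\partial D_1,\dots,\partial D_h$ with $D_1\subset\dots\subset D_h$ form a \emph{nest of depth $h$}, and any point of $D_1\setminus Z(F)$ is a \emph{centre} of the nest. We write $\dep F$ for the largest depth of a nest.
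\end{definition}

A real line through a centre is contained in no $D_j$, so it meets each oval of the nest at least twice. Hence $\dep F\le\lfloor d/2\rfloor$, and $F$ is hyperbolic if equality holds. The converse is \cite[Theorem 5.2]{HV}. Thus hyperbolic hypersurfaces are those with the deepest possible nest. Le Texier \cite{LT}, extending work of Speyer \cite{Sp}, characterised the hyperbolic plane curves near the non-singular tropical limit. Here we measure the set of all hyperbolic forms.

The standard measure for this purpose is Kostlan's \cite{Ko}: one takes $F=\sum_{|a|=d}\xi_a\binom da^{1/2}x^a$ with independent standard Gaussians $\xi_a$. Gayet and Welschinger \cite{GW} proved that nearly maximal curves are exponentially rare. Diatta and Lerario \cite{DL} proved that a nest of depth proportional to $d$ has probability $O(e^{-cd})$. We find the true order of the exponent, together with its leading coefficient.

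To state the result, let $\omega$ be the Fubini--Study form on $\pr^n(\C)$ with $\int\omega^n=1$, and let $E$ be the Monge--Amp\`ere energy of $\omega$-plurisubharmonic functions (Section~\ref{SecEnergy}). Let $O(n)$ be the group of real rotations and reflections about the point $e=[1:0:\dots:0]$, and let $L$ be a real line through $e$. Let $\K_\lambda$ be the convex set of $\omega$-plurisubharmonic functions $\varphi\le0$ which are invariant under $O(n)$ and complex conjugation, and for which the probability measure $(\omega+dd^c\varphi)|_{L(\C)}$ gives mass at least $\lambda$ to $L(\R)$. Put
\[ I_n(\lambda)=-\max_{\varphi\in\K_\lambda}E(\varphi),\qquad 0\le\lambda\le1. \]
The maximum is attained at a unique function $\varphi_\lambda$. The function $I_n$ is continuous, convex and strictly increasing, with $I_n(0)=0$ (Proposition~\ref{PropRate}).

\begin{theorem}[Theorem \ref{ThMain}]\label{IntroMain}
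Let $h_d\le d/2$ be integers with $2h_d/d\to\lambda\in(0,1]$. Then
\[ \lim_{d\to\infty}\frac{\log\Prob(\dep F\ge h_d)}{d^{\,n+1}}=-\frac{I_n(\lambda)}{n!}. \]
\end{theorem}

\begin{corollary}[Theorem \ref{ThMain}, Propositions \ref{PropHarm} and \ref{PropPlane}]\label{IntroCor}
A Kostlan form is hyperbolic with probability $\exp(-(\gamma_n+o(1))d^{n+1})$, where $\gamma_n=I_n(1)/n!>0$. For plane curves,
\[ 0.0799<\frac5{24}+\frac\pi{12}-\frac{\log2}6-\frac{\log3}4\ \le\ \gamma_2\ \le\ \frac{1+2\log2}{24}<0.0995. \]
\end{corollary}

The maximiser describes almost all hypersurfaces with a deep nest. Let $\varphi_F$ be the normalised potential of $F$, defined in Section~\ref{SecKostlan}.

\begin{theorem}[Theorem \ref{ThShape}]\label{IntroShape}
Condition on $\dep F\ge h_d$, and rotate $F$ so that $e$ is a centre of a nest of depth $h_d$. Then $\varphi_F$ converges in probability to $\varphi_\lambda$ in $L^1$.
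\end{theorem}

We do not solve the extremal problem in closed form. Beyond its variational description, we only have the explicit bounds of Section~\ref{SecExplicit} for $I_n$. Our methods also say nothing about deterministic extremal questions on deep nests, such as the Hilbert number studied in \cite{DIK}.

Several of the ideas are borrowed. Zeitouni and Zelditch \cite{ZZ} expressed the large deviations of complex zeros on $\pr^1$ through an energy. The speed $d^{n+1}$ appears for complex hole probabilities in \cite{SZZ}, and averaging over rotations is a familiar device in that subject. Our main outside tool is the volume formula of Berman and Boucksom \cite{BB}. The construction in Section~\ref{SecLower} rests on the classical Hermite--Biehler argument, and the estimate in Section~\ref{SecPlane} is in the spirit of the Chebyshev transform \cite{WN}. What makes the problem solvable is that the depth of a nest, which is not a convex condition, relaxes without loss to a convex condition on the potential.

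Section~\ref{SecPot} collects the facts we need from pluripotential theory. In Section~\ref{SecRev} we study rotation invariant potentials and the rate function. Section~\ref{SecNest} proves Theorems~\ref{IntroMain} and~\ref{IntroShape}, and Section~\ref{SecExplicit} contains the explicit estimates.

\section{Potentials and volumes}\label{SecPot}

\subsection{The Kostlan norm}\label{SecKostlan}

Let $V_d$ be the space of real forms of degree $d$ in $n+1$ variables, and let $N=\dim V_d\sim d^n/n!$. The Kostlan norm $\|\cdot\|$ on $V_d\otimes\C$ makes the monomials $\binom da^{1/2}x^a$ orthonormal. It is invariant under $U(n+1)$ and satisfies
\begin{equation}\label{EqNorm}
\max_{|z|=1}|F(z)|\le\|F\|\le\sqrt N\max_{|z|=1}|F(z)|,\qquad z\in\C^{n+1}.
\end{equation}
Let $\B\subset V_d$ and $\B^\C\subset V_d\otimes\C$ be its unit balls. If $A\subset V_d$ is a measurable cone, then $\Prob(A)=\vol(A\cap R\B)/\vol(R\B)$ for every $R>0$. Singular forms have measure zero and will be ignored.

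The \emph{potential} of a form $F\ne0$ is the function
\[ \varphi_F(z)=\frac1d\log\frac{|F(z)|}{\|F\|\,|z|^d} \]
on $\pr^n(\C)$. By \eqref{EqNorm}, we have $-\frac{\log N}{2d}\le\sup\varphi_F\le0$.

\subsection{The energy}\label{SecEnergy}

Let $\PSH$ be the set of functions $\varphi\not\equiv-\infty$ on $\pr^n(\C)$ whose \emph{lift} $U(z)=\varphi([z])+\log|z|$ is plurisubharmonic on $\C^{n+1}$. We give it the $L^1$ topology. We call $\varphi$ \emph{real} if $\varphi(\bar z)=\varphi(z)$. The potential of a real form is a real element of $\PSH$.

For smooth $\varphi\in\PSH$, put
\[ E(\varphi)=\frac1{n+1}\sum_{j=0}^n\int\varphi\,(\omega+dd^c\varphi)^j\wedge\omega^{n-j}, \]
where $dd^c$ is normalised by $\omega=dd^c\log|z|$. For general $\varphi$, let $E(\varphi)\in[-\infty,\infty)$ be the infimum of $E(\psi)$ over smooth $\psi\in\PSH$ with $\psi\ge\varphi$. The following facts are standard, and hold on $\pr^1(\C)$ as well; see \cite{GZ}, \cite[Section 2]{BBGZ} and \cite[Section 1]{BBEGZ}.

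\begin{enumerate}
\item[(P1)] The sets $\{\varphi\in\PSH:-C\le\sup\varphi\le0\}$ are compact. For every continuous function $\psi$, the set $\{\varphi\in\PSH:\varphi<\psi\}$ is open (Hartogs' lemma).
\item[(P2)] Every $\varphi\in\PSH$ is the pointwise limit of a decreasing sequence of smooth elements of $\PSH$. By averaging, they can be taken real, or $O(n)$-invariant, when $\varphi$ is.
\item[(P3)] The functional $E$ is non-decreasing, concave, upper semicontinuous and $U(n+1)$-invariant, and $E(\varphi+c)=E(\varphi)+c$ for constants $c$. In particular it is continuous along decreasing sequences.
\item[(P4)] If $E(\varphi)$ and $E(\psi)$ are finite and $\varphi-\psi$ is not constant, then $E(\frac{\varphi+\psi}2)>\frac12(E(\varphi)+E(\psi))$.
\end{enumerate}

\subsection{Volumes of weighted balls}

For continuous $\psi\in\PSH$, put
\[ B^\C(\psi)=\{F\in V_d\otimes\C:\ |F(z)|\le e^{d\psi([z])}|z|^d\text{ for all }z\ne0\},\qquad B(\psi)=B^\C(\psi)\cap V_d. \]

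\begin{theorem}[{\cite[Theorem A]{BB}}]\label{ThBB}
For every continuous $\psi\in\PSH$,
\[ \lim_{d\to\infty}\frac1{2dN}\log\frac{\vol B^\C(\psi)}{\vol B^\C(0)}=E(\psi). \]
\end{theorem}

By \eqref{EqNorm}, one may replace $B^\C(0)$ by $\B^\C$. If $\psi$ is real, then $B^\C(\psi)\subset B(\psi)+iB(\psi)\subset2B^\C(\psi)$, and the same inclusions hold for $\B$. Therefore, for real continuous $\psi\in\PSH$,
\begin{equation}\label{EqVol}
\lim_{d\to\infty}\frac1{dN}\log\frac{\vol B(\psi)}{\vol\B}=E(\psi).
\end{equation}

\section{Potentials of revolution}\label{SecRev}

We write $z=(x_0,x)$ with $x\in\C^n$, and $x\cdot x=\sum_{j\geq 1} x_j^2$. The group $O(n)$ acts on $x$, and \emph{invariant} means invariant under this action. We take for $L$ the line $\{[x_0:r:0:\dots:0]\}$.

\subsection{The real mass}

For invariant $\varphi\in\PSH$ with lift $U$, put $u(x_0,r)=U(x_0,r,0,\dots,0)$. Restriction to a line is not continuous on $\PSH$, but it is continuous on invariant functions.

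\begin{lemma}\label{LemRestr}
The function $u$ is not identically $-\infty$. If invariant functions $\varphi_j$ converge to $\varphi$ in $\PSH$, then $u_j\to u$ in $L^1_{\mathrm{loc}}(\C^2)$.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be a non-zero smooth function with compact support in $\{r\ne0\}\subset\C^2$. For $t\in\C$, put
\[ f(t)=\int_{\C^2}\chi(x_0,r)\,U(x_0,r\cosh t,ir\sinh t,0,\dots,0). \]
This function is subharmonic or identically $-\infty$. Adding an imaginary number to $t$ amounts to a real rotation of $(x_1,x_2)$, so $f$ depends only on $\operatorname{Re}t$. Hence $f$ is either a finite convex function on $\R$ or identically $-\infty$.

The non-real points of the quadric $\{x\cdot x=1\}$ are the points $a\cosh t+ib\sinh t$, with $t>0$ and $(a,b)$ an orthonormal pair in $\R^n$. It follows that the map
\[ (g,x_0,r,t)\mapsto\bigl(x_0,\ g(r\cosh t,ir\sinh t,0,\dots,0)\bigr) \]
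is a submersion from $O(n)\times\{r\ne0\}\times(\R\setminus\{0\})$ to $\C^{n+1}$. So for a test function $\eta$ on $\R\setminus\{0\}$, the integral $\int\eta f$ is the integral of $U$ against a test function on $\C^{n+1}$ which depends only on $\chi$ and $\eta$.

In particular $f$ is finite. As $f(0)=\int\chi u$, this proves the first assertion. Moreover, the functions $f_j$ attached to $\varphi_j$ converge to $f$ as distributions on $\R\setminus\{0\}$. Being convex, they converge pointwise there, and then also at $0$. Thus $u_j\to u$ as distributions on $\{r\ne0\}$. The $u_j$ are plurisubharmonic and locally uniformly bounded above, so by compactness they converge to $u$ in $L^1_{\mathrm{loc}}(\C^2)$.
\end{proof}

\begin{definition}
For invariant $\varphi\in\PSH$, let $\mu_\varphi$ be the probability measure $(\omega+dd^c\varphi)|_{L(\C)}$. The \emph{real mass} of $\varphi$ is $m(\varphi)=\mu_\varphi(L(\R))$.
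\end{definition}

By Lemma~\ref{LemRestr}, the measure $\mu_\varphi$ is weakly continuous in $\varphi$. Since $L(\R)$ is closed, the affine function $m$ is upper semicontinuous. Hence
\[ \K_\lambda=\{\varphi\in\PSH\text{ real and invariant}:\ \varphi\le0,\ m(\varphi)\ge\lambda\} \]
is closed and convex.

\begin{example}\label{ExLie}
The Lie norm $\nu(z)=\bigl(|z|^2+\sqrt{|z|^4-|z\cdot z|^2}\bigr)^{1/2}$ is a norm on $\C^{n+1}$ with $|z|\le\nu(z)\le\sqrt2|z|$. On $L$ it equals $\max|x_0\pm ir|$, whose logarithm is pluriharmonic away from $L(\R)$. So $\log\bigl(\nu(z)/(\sqrt2|z|)\bigr)$ belongs to $\K_1$ and has energy at least $-\frac12\log2$.
\end{example}

\subsection{Averaging}

For $\varphi\in\PSH$, let $\bar\varphi=\int_{O(n)}\varphi\circ g\,dg$. This is an invariant element of $\PSH$, and it depends continuously on $\varphi$.

\begin{lemma}\label{LemAv}
\begin{enumerate}
\item We have $E(\bar\varphi)\ge E(\varphi)$. The inequality is strict if $E(\varphi)$ is finite and $\varphi$ is not invariant.
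\item If $F$ has a nest of depth $h$ with centre $e$, then $m(\bar\varphi_F)\ge2h/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\bar\varphi$ is a limit of finite convex combinations of the $\varphi\circ g$, so (P3) gives the inequality. Suppose that $\varphi\circ g\ne\varphi$. These two functions have the same integral, so their difference is not constant. Their midpoint has the same average as $\varphi$, and has larger energy by (P4).

(2) Since $F(e)\ne0$, the restrictions $(F\circ g)|_L$ form a compact family of non-zero binary forms. By Fubini's theorem, $\mu_{\bar\varphi_F}$ is the average of their root counting measures, divided by $d$. Each of these forms has at least $2h$ real roots.
\end{proof}

\subsection{The rate function}

\begin{proposition}\label{PropRate}
For each $\lambda\in[0,1]$, the energy attains a finite maximum $-I_n(\lambda)$ on $\K_\lambda$, at a unique point $\varphi_\lambda$. The function $I_n$ is continuous, convex and strictly increasing, and $I_n(0)=0$.
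\end{proposition}

\begin{proof}
By Example~\ref{ExLie} and the inequality $E(\varphi)\le\sup\varphi$, we may restrict to the compact set on which $\sup\varphi\ge-\frac12\log2$. So the maximum is finite and attained. Every maximiser has supremum $0$, and two maximisers differ by a constant by (P4). This gives uniqueness, and $\varphi_0=0$.

Since $m$ is affine and $E$ is concave, $I_n$ is convex. For $\lambda>0$ we have $0\notin\K_\lambda$, so $I_n(\lambda)>0$ by the uniqueness of $\varphi_0$. A non-negative convex function vanishing only at $0$ is strictly increasing, and continuous on $[0,1)$. Finally, a limit point of $\varphi_\lambda$ as $\lambda\to1$ lies in $\K_1$. Upper semicontinuity of $E$ then gives continuity at $1$.
\end{proof}

\section{The probability of a deep nest}\label{SecNest}

In this section we fix integers $h_d\le d/2$ with $2h_d/d\to\lambda\in(0,1]$, and we put $A_d=\{F\in V_d:\dep F\ge h_d\}$.

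\subsection{The upper bound}

We say that $g\in O(n+1)$ \emph{centres} $F\in A_d$ if $F\circ g$ has a nest of depth $h_d$ with centre $e$. For an open neighbourhood $\mathcal U$ of $\varphi_\lambda$ in $\PSH$, let $A_d(\mathcal U)$ be the set of $F\in A_d$ such that $\varphi_{F\circ g}\notin\mathcal U$ for some $g$ which centres $F$.

\begin{proposition}\label{PropUpper}
We have
\[ \limsup_{d\to\infty}\frac{\log\Prob(A_d)}{dN}\le-I_n(\lambda),\qquad\limsup_{d\to\infty}\frac{\log\Prob(A_d(\mathcal U))}{dN}<-I_n(\lambda). \]
\end{proposition}

\begin{proof}
Let $A'_d$ denote either $A_d$ or $A_d(\mathcal U)$. Let $\Lambda$ be the set of limits of sequences $\varphi_{F_j}$ with $F_j\in A'_{d_j}$ and $d_j\to\infty$. By (P1), the set $\Lambda$ is compact, and each of its neighbourhoods contains the potentials of all $F\in A'_d$ for large $d$. If $\Lambda$ is empty, then so is $A_d'$ for large $d$, and there is nothing to prove.

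Let $\varphi=\lim\varphi_{F_j}\in\Lambda$. Choose $g_j$ centring $F_j$, with $\varphi_{F_j\circ g_j}\notin\mathcal U$ in the second case. After passing to a subsequence, $g_j\to g$ and $\varphi_{F_j\circ g_j}\to\varphi\circ g$. By Lemma~\ref{LemAv}(2) and the upper semicontinuity of $m$, the average of $\varphi\circ g$ lies in $\K_\lambda$. Hence
\[ E(\varphi)=E(\varphi\circ g)\le E(\overline{\varphi\circ g})\le-I_n(\lambda). \]
By Lemma~\ref{LemAv}(1) and Proposition~\ref{PropRate}, equality forces $\varphi\circ g=\varphi_\lambda$, which is excluded in the second case. The maximum $M$ of $E$ on $\Lambda$ is attained. Thus $M\le-I_n(\lambda)$, with strict inequality in the second case.

Let $M'>M$. By (P2) and (P3), every $\varphi\in\Lambda$ satisfies $\varphi<\psi$ for some smooth real $\psi\in\PSH$ with $E(\psi)<M'$. By (P1), finitely many of the open sets $\{\varphi'<\psi\}$ cover $\Lambda$, say those given by $\psi_1,\dots,\psi_q$. For large $d$ we get $A'_d\cap\B\subset B(\psi_1)\cup\dots\cup B(\psi_q)$. By \eqref{EqVol}, the upper limit in the statement is at most $M'$, and therefore at most $M$.
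\end{proof}

\subsection{The lower bound}\label{SecLower}

We now recover nests from potentials. For $0\le\theta\le\pi/2$, let $S_\theta$ be the set of points of the real unit sphere with $x_0=\cos\theta$.

\begin{lemma}\label{LemSigns}
Let $0=\theta_0<\dots<\theta_h\le\pi/2$. If $F$ is non-singular and $(-1)^jF>0$ on $S_{\theta_j}$ for all $j$, then $\dep F\ge h$.
\end{lemma}

\begin{proof}
Identify the open hemisphere $x_0>0$ with the affine chart $\R^n$ centred at $e$. The zeros of $F$ between $S_{\theta_{j-1}}$ and $S_{\theta_j}$ form a compact hypersurface of $\R^n$. A generic ray from $e$ meets it an odd number of times, so one of its components encloses $e$. The region $D_j$ bounded by this component contains the ball $\{\theta\le\theta_{j-1}\}$ and lies in $\{\theta<\theta_j\}$. Hence $D_1\subset\dots\subset D_h$.
\end{proof}

\begin{proposition}\label{PropConstr}
Let $\varphi\in\K_\lambda$ and $\varepsilon>0$. There is a continuous function $w\ge\varphi-\varepsilon$ on $\pr^n(\R)$ with the following property. For all large $d$, there exist $F_d\in V_d$ and $0=\theta_0<\dots<\theta_{h_d}\le\pi/2$ such that
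\[ |F_d(z)|\le2e^{2\varepsilon d}|z|^d\ \text{ on }\C^{n+1},\qquad(-1)^jF_d\ge e^{d(w-\varepsilon)}\ \text{ on }S_{\theta_j}. \]
\end{proposition}

\begin{proof}
We use the coordinates $\alpha=x_0+ir$, $\beta=x_0-ir$ and $\zeta=\alpha/\beta$ on $L$. Then $L(\R)$ is the circle $|\zeta|=1$, and the reflection $r\mapsto-r$ exchanges $\alpha$ and $\beta$. As $\varphi$ is real and invariant, $\mu_\varphi$ is preserved by $\zeta\mapsto1/\zeta$ and by $\zeta\mapsto\bar\zeta$. Let $\sigma$ and $\sigma'$ be its restrictions to $|\zeta|=1$ and $|\zeta|<1$. Their masses are $m=m(\varphi)$ and $(1-m)/2$.

\smallskip
\emph{Step 1: regularisation.} For $0<\rho\le1$, put
\begin{align*}
p_\rho(\alpha,\beta)&=\int\log|\alpha-\rho a\beta|\,d\sigma(a),\\
q_\rho(\alpha,\beta)&=\int\bigl(\log|\alpha-\rho b\beta|+\log|\beta-\rho b\alpha|\bigr)\,d\sigma'(b).
\end{align*}
The functions $u$ and $p_1+q_1$ define the same measure on $L(\C)$, so $u=p_1+q_1+c$ for a constant $c$. Moreover $p_1$ is symmetric in $\alpha$ and $\beta$. Put
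\[ u_\rho=\max\bigl(p_\rho(\alpha,\beta),p_\rho(\beta,\alpha)\bigr)+q_\rho+c. \]
Then $u_\rho\to u$ in $L^1_{\mathrm{loc}}$ as $\rho\to1$. Since $\varphi\le0$, Hartogs' lemma lets us fix $\rho<1$ such that
\begin{equation}\label{EqRho}
u_\rho\le\tfrac12\log(|x_0|^2+|r|^2)+\varepsilon\qquad\text{and}\qquad-\tfrac12\log\rho\le\varepsilon.
\end{equation}
For $|a|\le1$ we have
\[ |1-\rho a|^2-\rho|1-a|^2=(1-\rho)(1-\rho|a|^2)\ge0. \]
It follows that $u_\rho\ge u+\frac12\log\rho\ge u-\varepsilon$ at real points. At real points the two terms of the maximum agree, and $u_\rho$ is continuous away from the origin. For a real unit vector $(x_0,x)$, set $w=u_\rho(x_0,|x|)$, in the coordinates $(x_0,r)$. This defines a continuous function on $\pr^n(\R)$, and $w\ge\varphi-\varepsilon$ because $\varphi$ is invariant.

\smallskip
\emph{Step 2: the forms.} Since $m\ge\lambda$, we can write $d=k+2l$ with $k\ge2h_d$, $l\ge0$ and $k/d\to m$. Choose multisets $\{a_1,\dots,a_k\}$ and $\{b_1,\dots,b_l\}$ in the disc $|\zeta|\le\rho$, each stable under conjugation, such that $\frac1d\sum\delta_{a_j}$ and $\frac1d\sum\delta_{b_j}$ converge weakly to the images of $\sigma$ and $\sigma'$ under $\zeta\mapsto\rho\zeta$. Put
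\[ G=\prod_j(\alpha-a_j\beta),\qquad H=\prod_j(\alpha-b_j\beta),\qquad f_d=e^{dc}(G+G^*)HH^*, \]
where the star exchanges $\alpha$ and $\beta$. At real points, $G^*=\bar G$ and $H^*=\bar H$. So $f_d$ is a real binary form in $(x_0,r)$, even in $r$. Substituting $r^2=x\cdot x$ gives a form $F_d\in V_d$.

The functions $c+\frac1d\log|GHH^*|$ converge to $p_\rho+q_\rho+c\le u_\rho$ in $L^1_{\mathrm{loc}}$. By \eqref{EqRho} and Hartogs' lemma, for large $d$,
\[ e^{dc}|GHH^*|\le e^{2\varepsilon d}(|x_0|^2+|r|^2)^{d/2}. \]
By symmetry the same holds with $G^*$ in place of $G$. As $|x\cdot x|\le|x|^2$, this gives the first inequality of the statement.

\smallskip
\emph{Step 3: the signs.} At $(x_0,r)=(\cos\theta,\sin\theta)$ we have $G=e^{ik\theta}\prod(1-a_je^{-2i\theta})$. A continuous argument of $G$ is $k\theta+\sum\operatorname{Arg}(1-a_je^{-2i\theta})$. By conjugation symmetry, it equals $0$ at $\theta=0$ and $k\pi/2\ge h_d\pi$ at $\theta=\pi/2$. Let $\theta_j$ be the first angle at which it equals $j\pi$. Then
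\[ (-1)^jF_d=2e^{dc}|G||H|^2\quad\text{on }S_{\theta_j}. \]
The points $a_j$ and $b_j$ stay at distance at least $1-\rho$ from the unit circle. Hence $c+\frac1d\log(|G||H|^2)$ converges to $w$ uniformly in $\theta$, which gives the second inequality.
\end{proof}

\begin{proposition}\label{PropLower}
We have $\displaystyle\liminf_{d\to\infty}\frac{\log\Prob(A_d)}{dN}\ge-I_n(\lambda)$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{PropConstr} to $\varphi=\varphi_\lambda$. By (P2) and compactness, there is a smooth real $\psi\in\PSH$ with $\psi\ge\varphi$, such that $\psi<\varepsilon$ on $\pr^n(\C)$ and $\psi<w+2\varepsilon$ on $\pr^n(\R)$.

Let $P\in B(\psi-3\varepsilon)$. Then $|P|<e^{d(w-\varepsilon)}$ on the real unit sphere, so $F_d+P$ has the sign of $F_d$ on each $S_{\theta_j}$. By Lemma~\ref{LemSigns}, we have $F_d+P\in A_d$ for almost every such $P$. By \eqref{EqNorm}, we also have $\|F_d+P\|\le e^{3\varepsilon d}$ for large $d$. Therefore
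\[ \Prob(A_d)\ge\frac{\vol B(\psi-3\varepsilon)}{\vol(e^{3\varepsilon d}\B)}. \]
By \eqref{EqVol}, the lower limit is at least $E(\psi)-6\varepsilon\ge-I_n(\lambda)-6\varepsilon$.
\end{proof}

\subsection{The rate and the limit shape}

Since $dN\sim d^{n+1}/n!$, Propositions~\ref{PropUpper} and~\ref{PropLower} prove the two main results.

\begin{theorem}[Theorem \ref{IntroMain}]\label{ThMain}
We have
\[ \log\Prob(\dep F\ge h_d)=-\Bigl(\frac{I_n(\lambda)}{n!}+o(1)\Bigr)d^{n+1}. \]
The case $h_d=\lfloor d/2\rfloor$ gives the probability that $F$ is hyperbolic.
\end{theorem}

\begin{theorem}[Theorem \ref{IntroShape}]\label{ThShape}
For every open neighbourhood $\mathcal U$ of $\varphi_\lambda$, there is $c>0$ such that
\[ \Prob\bigl(A_d(\mathcal U)\mid A_d\bigr)\le e^{-cd^{n+1}} \]
for all large $d$.
\end{theorem}

For hyperbolic hypersurfaces, the limit shape governs the spacing of the ovals.

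\begin{corollary}
Condition $F$ to be hyperbolic, and rotate it so that $e$ is a centre of its maximal nest. Then the distribution of the roots of $F$ on a real line through $e$, averaged over $O(n)$, converges weakly in probability to $\mu_{\varphi_1}$.
\end{corollary}

\begin{proof}
This distribution is $\mu_{\bar\varphi_F}$, which is a continuous function of $\varphi_F$ by Lemma~\ref{LemRestr}. Apply Theorem~\ref{ThShape}.
\end{proof}

\section{Explicit estimates}\label{SecExplicit}

\subsection{An upper bound in every dimension}

Put
\[ J(s)=\tfrac12(1+s)\log(1+s)+\tfrac12(1-s)\log(1-s),\qquad\text{so that }J'=\artanh. \]

\begin{proposition}\label{PropHarm}
We have $\displaystyle I_n(\lambda)\le\frac12\int_0^\lambda s^n\artanh s\,ds$. In particular, $I_2(1)\le\frac{1+2\log2}{12}$.
\end{proposition}

\begin{proof}
Let $\lambda>0$, and write $d=k+2l$ with $k\ge2h_d$ and $k/d\to\lambda$. Let $F_d$ be the form obtained from $\frac12(\alpha^k+\beta^k)(\alpha\beta)^l$ by substituting $r^2=x\cdot x$. It equals $\cos k\theta$ on $S_\theta$. Maximising $|\alpha|^{k+l}|\beta|^l$ subject to $|\alpha|^2+|\beta|^2\le2$ gives $\|F_d\|\le Re^{o(d)}$, where $R=e^{dJ(\lambda)/2}$.

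Choose a basis of $V_d$ consisting of forms $Q=(z\cdot z)^{j}Y$, with $Y$ harmonic of degree $\ell=d-2j$, and orthonormal for the uniform probability measure on $S^n$. It is orthogonal for the Kostlan norm. We have $\max_{S^n}|Q|\le\sqrt N$, and the classical formula for the norm (see \cite{Ko}) gives
\[ \|Q\|^2=\frac{2^d\,j!\,\Gamma(j+\ell+\frac{n+1}2)}{d!\,\Gamma(\frac{n+1}2)}=\exp\bigl(dJ(\ell/d)+O(\log d)\bigr). \]
Consider the box of forms $P=\sum c_QQ$ with $|c_Q|\le N^{-2}\min(1,R/\|Q\|)$. They satisfy $\max_{S^n}|P|<1$ and $\|P\|\le R$. By Lemma~\ref{LemSigns}, almost all the forms $F_d+P$ lie in $A_d$. Comparing volumes, we obtain
\[ \Prob(A_d)\ge e^{-o(dN)}\prod_Q\min(1,\|Q\|/R). \]
As $Q$ runs through the basis, the limiting distribution of $\ell/d$ is $ns^{n-1}ds$ on $[0,1]$. By Theorem~\ref{ThMain},
\[ I_n(\lambda)\le\frac12\int_0^\lambda(J(\lambda)-J(s))\,ns^{n-1}\,ds, \]
and we integrate by parts.
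\end{proof}

\subsection{The case of plane curves}\label{SecPlane}

\begin{proposition}\label{PropPlane}
We have $\displaystyle I_2(1)\ge\frac5{12}+\frac\pi6-\frac{\log2}3-\frac{\log3}2$.
\end{proposition}

\begin{proof}
Let $\varphi=\varphi_1$, and let $\psi\ge\varphi$ be a smooth invariant element of $\PSH$. For real $s$, put $v_\psi(s)=\psi([s:1:0])+\frac12\log(1+s^2)$, and define $v_\varphi$ in the same way.

\smallskip
\emph{Step 1: a bound for the volume.} Expand complex forms in the basis
\[ Q_{ab}=x_0^{d-a-b}(x_1+ix_2)^a(x_1-ix_2)^b, \]
ordered so that $a+b$ is non-decreasing. By unitary invariance, this basis is orthogonal, with $\|Q_{ab}\|^2=2^{a+b}a!\,b!\,(d-a-b)!/d!$. The mean of the entropy $-\sum t_j\log t_j$ over the standard triangle is $5/6$. Stirling's formula therefore gives
\[ \frac1{dN}\sum_{a,b}\log\|Q_{ab}\|\longrightarrow\frac{\log2}3-\frac5{12}. \]
Let $M_{ab}$ be the largest modulus of the coefficient $c_{ab}$ among the forms of $B^\C(\psi)$ whose earlier coefficients vanish. Among parallel sections of a symmetric convex body, the central one has the largest volume. By induction, $\vol B^\C(\psi)\le\prod\pi M_{ab}^2$ in the coordinates $c_{ab}$. Theorem~\ref{ThBB} now gives
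\begin{equation}\label{EqCheb}
E(\psi)\le\frac{\log2}3-\frac5{12}+\limsup_{d\to\infty}\frac1{dN}\sum_{a,b}\log M_{ab}.
\end{equation}

\emph{Step 2: a bound for each coefficient.} Take a form $F$ realising $M_{ab}$. The Fourier coefficient of order $a-b$ of $\vartheta\mapsto F(s,\cos\vartheta,\sin\vartheta)$ is a polynomial in $s$ with leading term $c_{ab}s^{d-a-b}$. For real $s$, its modulus is at most $e^{dv_\psi(s)}$.

Let $\kappa_R$ be the arcsine law on $[-R,R]$. It satisfies $\int\log|s-s_0|\,d\kappa_R(s)\ge\log(R/2)$ for all $s_0\in\C$. Hence, for every $R>0$,
\[ \frac1d\log M_{ab}\le\int v_\psi\,d\kappa_R+\Bigl(1-\frac{a+b}d\Bigr)\log\frac2R. \]
Fix $y>0$ and put $R(\tau)=y\sqrt{1-\tau^4}/\tau^2$. We apply this bound with $R=R\bigl(\frac{a+b+1}{d+2}\bigr)$. The limiting distribution of $\tau=(a+b)/d$ is $2\tau\,d\tau$, and the integrands have only logarithmic singularities at the endpoints. So the upper limit in \eqref{EqCheb} is at most
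\[ \int v_\psi\,d\kappa+\int_0^12\tau(1-\tau)\log\frac2{R(\tau)}\,d\tau,\qquad\text{where }\kappa=\int_0^1\kappa_{R(\tau)}\,2\tau\,d\tau. \]

\emph{Step 3: evaluation.} The variable $T=\tau^2$ is uniform on $[0,1]$, and $\kappa$ is the law of $y\sqrt{1-T^2}\cos\vartheta/T$ for an independent uniform angle $\vartheta$. By Archimedes' theorem, this is the law of $yX_1/|X_3|$ for a uniform point $X$ of $S^2$. That is the Cauchy law of scale $y$, the harmonic measure of the upper half-plane at $iy$.

Since $m(\varphi)=1$, the function $u$ is, up to a constant, an average of logarithms of moduli of real linear forms. The Poisson formula applies to each of them, so
\[ \int v_\varphi\,d\kappa=u(iy,1)\le\tfrac12\log(1+y^2). \]
For the second integral we use
\[ \int_0^12\tau(1-\tau)\log\tau\,d\tau=-\frac5{18},\qquad\int_0^12\tau(1-\tau)\log(1-\tau^4)\,d\tau=\frac\pi3-\frac{10}9, \]
which give the value $\frac13\log\frac2y-\frac\pi6$. Let $\psi$ decrease to $\varphi$. By monotone convergence,
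\[ -I_2(1)=E(\varphi)\le\frac{\log2}3-\frac5{12}+\frac12\log(1+y^2)+\frac13\log\frac2y-\frac\pi6. \]
Taking $y=1/\sqrt2$ proves the proposition.
\end{proof}

Since $\gamma_2=I_2(1)/2$, this completes the proof of Corollary~\ref{IntroCor}.

\end{document}
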